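\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\def\ex{{\rm ex}}
\def\IB{{\rm B}_{\rm ind}}
\def\cF{{\mathcal F}}
\def\cH{{\mathcal H}}
\def\F{{\mathbb F}}
\def\K{{\mathbb K}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}

\title{Tur\'an exponents of graphs and progression-free sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p$ be a large prime, and let $p^{(1-\theta)j+o(j)}$ be the largest size of a subset of $\F_p^j$ with no $\ell$-term arithmetic progression. We construct a finite family $\cF$ of bipartite graphs with
\[\ex(n,\cF)=n^{(31-2\theta)/(21-\theta)+o(1)}.\]
So the Tur\'an exponent of a finite family of graphs can encode the exact solution of the cap set problem over $\F_p$. A second family has a Tur\'an number which is not of order $n^{a}(\log n)^{b}$ for any $a$ and $b$. Both results also hold for $r$-uniform hypergraphs with no member of $\cF$ as a trace, for every $r$.
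\end{abstract}

\section{Definitions, Tur\'an exponents}

For a family $\cF$ of graphs, $\ex(n,\cF)$ is the largest number of edges in an $n$-vertex graph with no subgraph in $\cF$. If $\ex(n,\cF)=n^{\alpha+o(1)}$, we call $\alpha$ the \emph{Tur\'an exponent} of $\cF$.

\begin{definition}
A hypergraph $\cH$ contains an {\bf induced Berge $F$} if $V(F)$ can be identified with a set $W\subseteq V(\cH)$ so that every edge of $F$ equals $e\cap W$ for some $e\in\cH$. The largest size of an $r$-uniform hypergraph on $n$ vertices with no induced Berge $F$ for any $F\in\cF$ is denoted by $\ex_r(n,\IB\cF)$.
\end{definition}

\subsection{Possible orders of magnitude}

F\"uredi and Luo~\cite{FL} proved that $\ex_r(n,\IB F)$ has the same order as $\max_{2\le s\le r}\ex(n,K_s,F)$, where $\ex(n,K_s,F)$ is the largest number of $s$-cliques in an $F$-free graph on $n$ vertices. This reduces the trace problem to graphs, and leaves the question of which orders of magnitude graphs can produce.

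The classical prediction is due to Erd\H os and Simonovits~\cite[Conjecture 1.6]{FS}: if a finite family $\cF$ contains a bipartite graph, then $\ex(n,\cF)\sim cn^{\alpha}$ with $c>0$ and $\alpha$ rational. Its \emph{weak form} asks only that the Tur\'an exponent exist and be rational. The corresponding questions for a single graph are recorded as open in~\cite{AB}.

The converse problem is solved. Bukh and Conlon~\cite{BC} realized every rational in $(1,2)$ by a finite family, and single graphs are now known to suffice~\cite{AB,CJ}. For hypergraphs, Ruzsa and Szemer\'edi~\cite{RS} showed that progression-free sets give Tur\'an numbers whose order is not a power of $n$; see also~\cite{FG}.

\subsection{Progression-free sets}

For a prime $p$ and $3\le\ell\le p$, let $r_\ell(\F_p^j)$ be the largest size of a subset of $\F_p^j$ containing no $x,x+v,\dots,x+(\ell-1)v$ with $v\ne0$. Products of such sets have the same property. Hence there is a number $\theta=\theta(p,\ell)\geq 0$ with
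\begin{equation}\label{eq:cap}
\lim_{j\to\infty}r_\ell(\F_p^j)^{1/j}=\sup_j r_\ell(\F_p^j)^{1/j}=p^{1-\theta}.
\end{equation}
Vectors in $\{0,\dots,(p-1)/2\}^j$ of equal Euclidean length show that $\theta\le\log 2/\log p$. For $\ell=3$ the method of Croot, Lev and Pach~\cite{CLP} and Ellenberg and Gijswijt~\cite{EG} gives $\theta=\Omega(1/\log p)$. Finding $\theta(p,3)$ is the cap set problem over $\F_p$. To our knowledge it is open for every $p$, and it is not known whether $\theta(p,\ell)>0$ for $\ell\ge4$.

\section{Main results}

\subsection{The exponent}

\begin{thm}\label{main}
There is a $p_0$ such that for every prime $p\ge p_0$ and every $3\le \ell\le p$ there is a finite family $\cF$ of bipartite graphs with
\[\ex(n,\cF)=n^{\alpha+o(1)},\qquad \alpha=\frac{31-2\theta}{21-\theta},\qquad \theta=\theta(p,\ell).\]
\end{thm}

The formula is exact, and $\alpha$ is a strictly decreasing function of $\theta$. So determining the Tur\'an exponents of finite families of graphs would solve the cap set problem for all large $p$. Deciding whether they equal $31/21$ would decide whether there is an exponential saving for longer progressions in $\F_p^j$. Since $\alpha$ is rational exactly when $\theta$ is, we also get the following.

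\begin{cor}\label{weak}
The weak form of the Erd\H os--Simonovits conjecture implies that the limit in~\eqref{eq:cap} is a rational power of $p$ for all $p\ge p_0$ and all $3\le\ell\le p$.
\end{cor}

We do not prove that any $\theta(p,\ell)$ is irrational, so the weak form is not refuted here. We also prove nothing about a single forbidden graph.

\subsection{Finer orders of magnitude, and traces}

The conjecture as stated in~\cite{FS} is false, even if logarithmic factors are allowed.

\begin{thm}\label{behrend}
There are a finite family $\cF$ of bipartite graphs and constants $c,C,\beta>0$ such that for all large $n$
\[n^{31/21}e^{-C\sqrt{\log n}}\le\ex(n,\cF)\le n^{31/21}e^{-c(\log n)^{\beta}}.\]
\end{thm}

\begin{cor}\label{trace}
For the families in Theorems~\ref{main} and~\ref{behrend}, and every $r\ge2$, we have $\ex_r(n,\IB\cF)=\Theta(\ex(n,\cF))$.
\end{cor}

The lower bounds come from covers of a projective plane in which each fiber is a progression-free subset of a finite field. We forbid all small graphs that do not occur in these covers. The main work is to show that an arbitrary dense graph with the same small subgraphs also has fibers, and that these lie in actual finite fields.

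Several ingredients are borrowed. The covers use the random polynomial method of Bukh~\cite{Bu} in the form given in~\cite{BC}. Recovering algebraic structure from local identities is in the spirit of Gowers and Long~\cite{GL}. Lemma~\ref{field} adapts the Balog--Szemer\'edi--Gowers theorem~\cite{Go}, Ruzsa's covering lemma and the ratio set argument of sum-product theory~\cite{BKT,TV} to a setting with no ambient field. Lemma~\ref{mix} follows the mixing argument for quasirandom groups~\cite{GoQ}.

\section{Constructions and proofs}

\subsection{Affine covers of a plane}

Let $\K$ be a finite field of odd order $\kappa$, and let $q=\kappa^{10}$. Let $\Pi$ be the incidence graph of the projective plane over $\F_q$. It has girth six and an automorphism exchanging points and lines. Thus the ends of a non-backtracking walk in $\Pi$ are distinct if its length is between one and five, and are not incident if its length is three. Let $\Gamma_0$ be the $q$-regular subgraph spanned by the affine points and the non-vertical lines. We identify each of its sides with $\K^{20}$.

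Given polynomials $\lambda,\tau:\K^{40}\to\K$, let $\Gamma$ consist of the edges of $\Gamma_0$ at which $\lambda\neq0$. For such an edge, with point $P$ and line $L$, put
\[\phi_{PL}(\xi)=\lambda(P,L)\xi+\tau(P,L),\qquad \phi_{LP}=\phi_{PL}^{-1}.\]
The \emph{holonomy} of a walk in $\Gamma$ is the composition of these maps along it. It is affine, so it is determined by its values at two points. The \emph{cover} $\widetilde\Gamma$ has vertex set $V(\Gamma_0)\times\K$ and edges joining $(P,\xi)$ to $(L,\phi_{PL}(\xi))$. Its projection to $\Gamma$ is \emph{locally injective}, that is, injective on each neighborhood.

Let $Q$ be the graph with vertices $u,v,w,a_i,b_j,c_{ij},z_{ij}$, where $i,j\in\{1,2\}$, and edges
\[ua_i,\quad vb_j,\quad wc_{ij},\quad z_{ij}a_i,\quad z_{ij}b_j,\quad z_{ij}c_{ij}.\]
Form $Q^*$ by deleting $w$ and attaching two new paths of length two at $z_{11}$, with ends $h_1,h_2$. The \emph{roots} of $Q^*$ are $u,v,h_1,h_2$ and the $c_{ij}$.

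\begin{lem}\label{cover}
There is an absolute constant $t$ such that, for all large $\kappa$, one can choose $\lambda$ and $\tau$ so that $\Gamma$ has at least $q^3/2$ edges and the following hold.
\begin{enumerate}
\item[{\rm(A)}] Let $C$ be a vertex, and let $H_1,H_2,\dots$ be distinct vertices on the other side, not incident with $C$. For each $i$ prescribe the images of one or two elements of $\K$, with ten prescriptions in all. Then at most $t$ vertices $Z$ have, for every $i$, a path $C,Z,L_i,H_i$ in $\Gamma$ whose holonomy is as prescribed.
\item[{\rm(B)}] Each placement of the roots extends to at most $t$ embeddings of $Q^*$ in $\widetilde\Gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $\lambda$ and $\tau$ independently and uniformly among the polynomials of degree at most $10^4$. Their values at any $10^4$ distinct edges are independent and uniform. By Markov's inequality, $\Gamma$ has at least $q^3/2$ edges with probability $1-O(1/\kappa)$.

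There are at most $\kappa^{250}$ choices of the data in (A) and (B). Fix one. The solutions are the $\K$-points of $W\setminus W'$, where $W$ and $W'$ are varieties over $\K$ defined by boundedly many polynomials of bounded degree in boundedly many variables. By~\cite[Lemma 2.7]{BC}, for large $\kappa$ such a set has at most $t$ or at least $\kappa/2$ elements, where $t$ depends only on these bounds. It remains to show that the second case has probability $O(\kappa^{-300})$.

In (A), a \emph{candidate} is a neighbor $Z$ of $C$ together with paths $C,Z,L_i,H_i$ in $\Gamma_0$. There are at most $q$ candidates. Discard the $O(1)$ candidates in which two of the $L_i$ coincide. Call the edges $ZL_i$ \emph{free}, and call any two distinct candidates \emph{compatible}.

In (B), a candidate is a locally injective homomorphism $Q^*\to\Gamma_0$ extending the projections of the roots. It is injective on the $z_{ij}$. It is determined by the image of any one $z_{ij}$, because two vertices of $\Pi$ have at most one common neighbor. So there are at most $q$ candidates, and each is the projection of at most one embedding. Discard the $O(1)$ candidates in which some $z_{ij}$ has the same image as a root. The free edges are the images of the ten edges at the $z_{ij}$ other than the $z_{ij}c_{ij}$. Two candidates are compatible if their images of $\{z_{ij}\}$ are disjoint. Each candidate is incompatible with $O(1)$ others.

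In both cases take $300$ pairwise compatible candidates. Their free edges are distinct from each other and from all their other edges. Expose $\lambda$ and $\tau$ on the other edges. For a candidate to give a solution, the maps on its free edges must now take ten prescribed values, which has probability at most $\kappa^{-10}=1/q$. These events are independent. So the expected number of ordered $300$-tuples of pairwise compatible solutions is at most $1$. If there are $\kappa/2$ solutions, then there are $\Omega(\kappa^{300})$ such tuples. Markov's inequality completes the proof.
\end{proof}

Fix such a cover, and let $A\subseteq\K$. A \emph{host} is the subgraph of $\widetilde\Gamma$ induced by the vertices $(P,\xi)$ with $\xi\in A$ and $(L,\xi)$ with $\xi\in A+a$. Choose $a$ to maximize the number of edges. By averaging, the host has
\begin{equation}\label{eq:host}
2\kappa^{20}|A|\ \text{ vertices and at least }\ \tfrac12\kappa^{29}|A|^2\ \text{ edges.}
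\end{equation}

For Theorem~\ref{main} we take one host for each large $j$, with $\K=\F_{p^j}$ and $A$ a largest set with no $\ell$-term progression. For Theorem~\ref{behrend} we take one host for each large prime $\kappa$, with $\ell=3$ and $A$ a set of Behrend~\cite{Be}, so $|A|\ge\kappa e^{-O(\sqrt{\log\kappa})}$. In either case let
\[\cF=\{\text{bipartite graphs on at most $K$ vertices which are subgraphs of no host}\},\]
where the constant $K$ is specified in the next subsection.

Every host is $\cF$-free. Consecutive values of $\kappa$ have bounded ratio, so~\eqref{eq:host} gives the lower bounds in both theorems. Note that $C_4\in\cF$. Also $\cF$ contains no forest, since the hosts have unbounded average degree.

\subsection{Charts and twins}

Suppose that some $\cF$-free graph has $n_0$ vertices and at least $n_0^{\alpha'}$ edges, where $\alpha'\ge1.475$ and $n_0$ is large. We first regularize it, following~\cite{ES}.

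Among its bipartite subgraphs choose one, with $v$ vertices and $e$ edges, that maximizes $e/v^{6/5}$. Then $v\ge n_0^{1/4}$ and $e\ge v^{\alpha'}/2$. For a large constant $k$, the $v/k$ vertices of largest degree meet $O(k\cdot k^{-6/5}e)\le e/2$ edges. To see this, split the other vertices into $k$ equal sets and use maximality. Delete these vertices, and then repeatedly delete vertices of degree less than $e/(4v)$.

We obtain an $\cF$-free bipartite graph $G$ with $n=\Omega(n_0^{1/4})$ vertices in which all degrees are $\Theta(d)$, where $d=\Omega(n^{\alpha'-1})$. Put
\[m=n/d^2.\]
Then $d\ge m^9$, and $m=\Omega(1)$ because $G$ is $C_4$-free. We keep this notation from now on.

A \emph{chart} is an embedding of an induced subgraph of $G$ into a host. In a chart, a vertex $x$ has a projection $\pi x\in V(\Gamma_0)$ and a label $\xi x\in\K$. Every set of at most $K$ vertices has a chart. Different charts need not be related, and they may use different fields.

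\begin{definition}
A statement is {\bf forced} if there is a set of boundedly many vertices, its {\bf witness}, such that the statement holds in every chart whose domain contains this set. Two vertices $x,x'$ on the same side of $G$ are {\bf twins} if $\pi x=\pi x'$ is forced.
\end{definition}

Here ``boundedly many'' means bounded in terms of $p$ and $\ell$. The proof has a bounded number of stages. At each stage a witness consists of boundedly many vertices and earlier witnesses. We take $K$ larger than all the sets that arise in this way; it does not depend on $G$. In particular, forced statements never contradict each other.

Distinct twins have distinct labels, and they are not joined by a path of length two or four. Each vertex has $\Omega(d^2)$ vertices at distance two, and for distinct twins these sets are disjoint. Hence
\begin{equation}\label{eq:twins}
\text{every vertex has $O(m)$ twins.}
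\end{equation}

To find twins we use Desargues' involution theorem in the following form.

\begin{lem}\label{desargues}
Map $Q$ to $\Pi$ by a locally injective homomorphism under which $u,v,w$ are points. Then the pairs of lines $\{wu,wv\}$, $\{c_{11},c_{22}\}$, $\{c_{12},c_{21}\}$ are pairwise disjoint. Given $w$, any five of these six lines determine the sixth.
\end{lem}

\begin{proof}
The point $w$ differs from $u,v$ and the $z_{ij}$, since it is joined to them by paths of length two or four. Paths of length three show that $u$ and $v$ lie on no $c_{ij}$. The $c_{ij}$ are distinct, so the pairs are disjoint.

Represent lines by vectors, and write brackets for determinants. For every vector $y$,
\[[y,a_1,a_2][y,b_1,b_2]-[y,a_1,b_1][y,a_2,b_2]+[y,a_1,b_2][y,a_2,b_1]=0.\]
Restrict $y$ to the two-dimensional space of lines through $w$. The three products become non-zero binary quadratic forms, and their zeros are the three pairs. Each form lies in the span of the other two, which have no common zero. Up to a scalar, only one form in that span vanishes at a given line. So one zero of the form determines the other.
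\end{proof}

For $\rho=(v,w,c_{11},c_{12},c_{21},c_{22})$ in $G$, let $\Lambda(\rho)$ be the set of $u$ such that $(u,\rho)$ extends to an embedding of $Q$ in $G$.

\begin{lem}\label{count}
Every vertex $u$ lies in $\Omega(n^2d^4m^{-10})$ and in $O(n^2d^3)$ of the sets $\Lambda(\rho)$. Only $O(nd^2)$ of these have prescribed $w$ and $c_{11}$. In particular $d=O(m^{10})$.
\end{lem}

\begin{proof}
By Lemma~\ref{desargues}, the vertices $u,v,w,c_{11},c_{12},c_{21}$ determine $\pi c_{22}$ in a chart. They therefore determine the neighbor $c_{22}$ of $w$. This gives the upper bounds.

For the lower bound, fix $u$. There are $\Omega(d^6)$ trees on seven distinct vertices with edges $ua,az,zb,bv,zc,cw$. For given $v$ and $w$, the pair $(a,b)$ determines the tree. These pairs form a bipartite graph between $N(u)$ and $N(v)$, with $\Omega(d^2/m^2)$ edges on average over $(v,w)$. By Cauchy--Schwarz and convexity, these graphs contain $\Omega(n^2d^4m^{-8})-O(n^2d^3)$ four-cycles in total.

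Each four-cycle gives a homomorphism $Q\to G$. As $G$ is $C_4$-free, it is locally injective unless $c_{11}=c_{22}$ or $c_{12}=c_{21}$. For given $v,w$ there are $O(d^3)$ such exceptions, since an exception is determined by the repeated vertex and two of its neighbors. Vertices on the same side of $Q$ are within distance four, so the other homomorphisms are embeddings. As $d\ge m^9$, there are $\Omega(n^2d^4m^{-8})$ of them.

Each embedding gives $\Omega(d^4)$ embeddings of $Q^*$. Property (B) holds in $G$, since $t+1$ embeddings fit into one chart. So each $(u,\rho)$ has $O(n^2/d^4)=O(m^2)$ extensions to $Q$, and the lower bound follows.
\end{proof}

From now on suppose that $\Delta$ is a number with
\begin{equation}\label{eq:Delta}
\max\{\log n,\ m^{10}/d\}\le\Delta\le m^{\varepsilon},
\end{equation}
where $\varepsilon>0$ is a small absolute constant. We write $f\lesssim g$ for $f\le\Delta^{O(1)}g$. All these exponents are absolute constants, and $\varepsilon$ is so small that every hidden factor is less than $m^{1/100}$.

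\begin{lem}\label{twin}
Every set $X'$ of vertices on one side of $G$ contains $\gtrsim|X'|/d^2$ pairwise twins.
\end{lem}

\begin{proof}
Call $(\rho,\rho')$ \emph{admissible} if $c_{11}=c_{11}'$ and $w\ne w'$. There are $O(n^3d^8)$ admissible pairs. By Lemma~\ref{count} and Cauchy--Schwarz, each $u$ lies in $\Lambda(\rho)\cap\Lambda(\rho')$ for $\gtrsim n^3d^6$ pairs with $c_{11}=c'_{11}$. Only $O(n^3d^5)$ of these have $w=w'$. So some admissible pair has $|X'\cap\Lambda(\rho)\cap\Lambda(\rho')|\gtrsim|X'|/d^2$.

Take two vertices of this intersection and a chart on their four copies of $Q$. By duality we may assume that they project to points. By Lemma~\ref{desargues}, both lie on one line through $\pi w$ and on one line through $\pi w'$, neither of which is $\pi c_{11}$. These lines meet $\pi c_{11}$ in different points, so they are distinct. Hence the two projections coincide.
\end{proof}

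Property (A) will mostly be used through the next lemma.

\begin{lem}\label{hash}
There is a constant $c_0$ with the following property. Let $x,y$ be on opposite sides of $G$, and let $Z\subseteq N(y)$ with $|Z|\ge c_0m^8$. Suppose that for all $z,z'\in Z$ it is forced that $\Gamma$ has walks of length three from $\pi y$ to $\pi x$, through $\pi z$ and through $\pi z'$, with the same holonomy. Then it is forced that $\pi x$ and $\pi y$ are incident.
\end{lem}

\begin{proof}
There are $\Omega(|Z|d^{18})$ ways to choose $z\in Z$ and nine paths of length two from $z$ that avoid $y$ and are disjoint apart from $z$. Let their ends be $h_1,\dots,h_9$. Call an $8$-tuple \emph{rich} if more than $t$ vertices of $Z$ have paths of length two, avoiding $y$, to all its members. Only $O(n^8d^2)=O(m^8d^{18})$ of our choices contain an $8$-tuple of ends that is not rich. So for large $c_0$ there is a choice in which all nine $8$-tuples are rich.

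Take a chart on this choice, on $t+1$ vertices $z$ with their paths for each $8$-tuple, and on the witnesses for these $z$. The $\pi h_i$ are distinct and not incident with $\pi y$. Choose an $8$-tuple whose projections avoid $\pi x$. Its $t+1$ vertices $z$ have distinct projections. For each of them, the holonomy from $\pi y$ through $\pi z$ to $\pi h_i$ sends $\xi y$ to $\xi h_i$. They also have the same holonomy to $\pi x$, which counts as two prescriptions. This contradicts (A) unless $\pi x$ is incident with $\pi y$.
\end{proof}

\subsection{Recovering a finite field}

A \emph{term} is a rational expression of bounded size in the labels of vertices, whose denominators are forced to be non-zero.

\begin{definition}
A set $\Phi$ of pairwise twins is {\bf framed} if it is identified with a subset of a finite field $E_\Phi$, and each $e\in E_\Phi$ has a term $\hat e$, so that the following are forced:
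\[\widehat{e+e'}=\hat e+\hat e',\qquad \widehat{ee'}=\hat e\,\hat e',\qquad \hat e\ne\hat e'\ \text{ for }e\ne e',\qquad \xi x=\xi x_0+\hat x\,(\xi x_1-\xi x_0)\ \text{ for }x\in\Phi.\]
Here $x_0,x_1$ are two fixed distinct twins of the vertices in $\Phi$. The last formula defines a label $\xi e$ for every $e\in E_\Phi$.
\end{definition}

Subsets of framed sets are framed. If all hosts have characteristic $p$, then so does $E_\Phi$, and in any case its characteristic is odd. An $\ell$-term progression in $E_\Phi$ is forced to have labels forming an $\ell$-term progression. So $\Phi$ contains none.

\begin{lem}\label{field}
Every set $X'$ of at least $n/\Delta$ vertices on one side $X$ of $G$ contains a framed set $\Phi$ with $|\Phi|\gtrsim m$ and $|E_\Phi|\lesssim m$.
\end{lem}

\begin{proof}
In formulas we write $x$ for $\xi x$, and every equation between terms is meant to be forced. We often use that twins with equal labels are the same vertex.

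\medskip\noindent\emph{Step 1: similar triples.}
By Lemma~\ref{twin}, we can split $X'$ and $X\setminus X'$, apart from $2n/\Delta^3$ vertices, into parts consisting of $\gtrsim m$ pairwise twins. There are $\lesssim d^2$ parts, each of size $O(m)$. There are $\gtrsim nd^4$ paths of length four that start in $X'$ and whose three vertices in $X$ lie in parts. So some parts $R\subseteq X'$ and $S$ are joined by $\gtrsim n=d^2m$ such paths.

For a part $\Theta$, let $M_\Theta\subseteq R\times S$ consist of the pairs joined by a path with middle vertex in $\Theta$. These paths all have the same projection. So $M_\Theta$ is a matching, each of its pairs comes from one path, and the labels of its pairs are related by one affine map. Shrink $R$, keeping $|R|\gtrsim m$, so that each of its vertices is covered by $\gtrsim d^2$ of the $M_\Theta$.

Two given pairs $(x_1,x_1')$, $(x_2,x'_2)$ with $x_1\neq x_2$ lie in $O(dm^8)\lesssim d^2/m^2$ common matchings. Indeed, they determine the holonomy of the projected path. So for each $y\in N(x_1)$, Lemma~\ref{hash} allows fewer than $c_0m^8$ of the paths $x_1,y,z,y',x_1'$, as $\pi y$ and $\pi x_1'$ are not incident.

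Let $B\subseteq R$ with $|B|\gtrsim m$. By convexity, the matchings contain $\gtrsim d^2m^3$ triples of distinct pairs from $B\times S$, counted with multiplicity. Hence they contain $\gtrsim m^5$ different triples $(x_i,x_i')_{i\le3}$. Each satisfies
\[\frac{x_3-x_1}{x_2-x_1}=\frac{x'_3-x'_1}{x'_2-x'_1},\]
so five of its vertices determine the sixth. By Cauchy--Schwarz, there are $\gtrsim m^7$ ways to choose two such triples with the same $x'_1,x'_2,x'_3$. The six vertices in $B$ leave $O(m^2)$ choices for the $x_i'$. We conclude that $B^6$ contains $\gtrsim m^5$ sextuples, with distinct $x_i$ and distinct $y_i$, such that
\begin{equation}\label{eq:sim}
\frac{x_3-x_1}{x_2-x_1}=\frac{y_3-y_1}{y_2-y_1}.
\end{equation}

\medskip\noindent\emph{Step 2: few sums.}
Call a family of $m^{O(1)}$ terms \emph{small} if it can be split into $\lesssim m$ \emph{blocks} of pairwise equal terms. Suppose that each term has $\gtrsim m^{k-1}$ representations from a pool of size $\lesssim m^k$, and that terms with a common representation are equal. Then the family is small, because a random sample of $\Delta^{O(1)}m$ members of the pool represents every term.

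Apply~\eqref{eq:sim} with $B=R$ and fix suitable $y_1,y_2,y_3$. We get a term $\omega\ne0,1$ and $\gtrsim m^2$ triples in $R$ with $x_3=(1-\omega)x_1+\omega x_2$. Any two members of a triple determine the third. Consider the bipartite graph of the pairs $(x_1,x_2)$.

As in~\cite{Go}, there is a set $B$ of $\gtrsim m$ vertices on its first side, any two of which are joined by $\gtrsim m^3$ walks of length four. Indeed, by averaging, some neighborhood $B_0$ has size $\gtrsim m$, and nine tenths of its ordered pairs have $\gtrsim m$ common neighbors. Let $B$ consist of the vertices that form such a pair with at least two thirds of $B_0$.

A walk from $b$ to $b'$ gives $(1-\omega)(b-b')=w_1-w_2+w_3-w_4$, where the $w_i\in R$ are the third members of its four triples. Different walks from $b$ give different quadruples. So the family $\{b-b':b,b'\in B\}$ is small. In one of its blocks, either member of a pair determines the other.

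At least half of the pairs lie in blocks of size $\gtrsim m$. So there are $b_0\in B$ and $B_1\subseteq B$, with $|B_1|\gtrsim m$, such that $(b,b_0)$ lies in such a block for each $b\in B_1$. Let $\Sigma_j$ be the family of signed sums of at most $j$ terms $b-b_0$ with $b\in B_1$.

We claim that $\Sigma_j$ is small for each fixed $j$. Given a sum of $k\le j$ terms, write its $i$th summand as $u_i-v_i$ with $u_i,v_i\in B$. This can be done in $\gtrsim m^k$ ways, and the sum equals
\[u_1+(u_2-v_1)+\dots+(u_k-v_{k-1})-v_k.\]
Represent it by $u_1$, $v_k$ and the blocks of the $k-1$ brackets. The pool has size $\lesssim m^{k+1}$. For a given sum, the representation determines $v_1,u_2,v_2,\dots$ in turn. This proves the claim.

\medskip\noindent\emph{Step 3: few products.}
Call a term $f$ \emph{good} if there are $j=O(1)$ and a set $T$ of $\lesssim1$ terms such that $f\cdot(b-b_0)$ equals a member of $T+\Sigma_j$ for every $b\in B_1$. Sums and differences of two good terms are good. So are products, by applying one factor and then the other.

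Apply~\eqref{eq:sim} to $B_1$ and fix suitable $x_1,y_1,y_2$. Put $f_x=(x-x_1)/(y_2-y_1)$. We get a set $\Phi\subseteq B_1$ with $|\Phi|\gtrsim m$ and the following property. For each $x\in\Phi$ there is a set $Y_x\subseteq B_1$ with $|Y_x|\gtrsim m$ such that, for $y\in Y_x$, the term $f_x\cdot(y-y_1)$ equals $x'-x_1$ for some $x'\in B_1$.

Each $f_x$ with $x\in \Phi$ is good. To see this, choose a maximal set $T'\subseteq B_1$ such that the terms $(g-b_0)+(y-b_0)$, with $g\in T'$ and $y\in Y_x$, lie in distinct blocks of $\Sigma_2$. Then $|T'|\lesssim1$. By maximality, every $b\in B_1$ satisfies $b=g+y-y'$ for some $g\in T'$ and $y,y'\in Y_x$. Hence $f_x\cdot(b-b_0)$ equals a member of $f_x\cdot(g-b_0)+\Sigma_2$.

\medskip\noindent\emph{Step 4: the field.}
A \emph{ratio} is a term
\[\frac{b_1-b_2}{b_3-b_4}=\frac{f_{b_1}-f_{b_2}}{f_{b_3}-f_{b_4}},\qquad b_i\in\Phi,\quad b_3\ne b_4.\]
Let $f,g$ be good, with $g\ne0$ forced. The family of terms $g\cdot(b-b_0)+f\cdot(b'-b_0)$ with $b,b'\in\Phi$ is small. So there are $\gtrsim m^3$ quadruples in $\Phi$ with $g\cdot(b_1-b_2)=f\cdot(b_3-b_4)$ and $(b_1,b_4)\ne(b_2,b_3)$. They all have $b_3\neq b_4$. Thus $f/g$ equals $\gtrsim m^3$ ratios.

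In particular, the sum, difference and product of two ratios equal ratios. A ratio is forced to be zero if $b_1=b_2$, and is forced to be non-zero otherwise. So any two ratios are either forced to be equal or forced to be different.

Since bounded sets have charts, forced equality is an equivalence relation on the ratios. For the same reason, addition and multiplication are well defined on the set $E_\Phi$ of equivalence classes and satisfy the ring axioms. A non-zero ratio is inverted by exchanging its numerator and denominator, so $E_\Phi$ is a field. Each class contains $\gtrsim m^3$ of the $O(m^4)$ ratios, so $|E_\Phi|\lesssim m$. Finally, choose two distinct vertices of $\Phi$ as the $x_0,x_1$ of the definition, and identify $x\in\Phi$ with $(x-x_0)/(x_1-x_0)$.
\end{proof}

\subsection{The graph of classes}

In this subsection the hosts are those of Theorem~\ref{main}. By Lemma~\ref{field}, we can cover all but $2n/\Delta$ vertices of $G$ by disjoint framed sets of a common size $s\gtrsim m$, with fields of order $\lesssim m$. We call these sets \emph{classes}, and write $\pi\Phi$ for the common projection of the vertices of $\Phi$. There are at most $N:=n/s\lesssim d^2$ classes. The edges between two classes form a matching.

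Call a pair of classes a \emph{link} if it spans at least $m/\Delta^{c_1}$ edges, where $c_1$ is a large absolute constant. Each class is in $\lesssim d$ links.

\begin{claim}
All but $O(nd/\Delta)$ edges of $G$ lie in links.
\end{claim}

\begin{proof}
Only $O(nd^2/\Delta)$ paths of length two meet an uncovered vertex. If a path of length two joins the classes $\Phi$ and $\Phi'$, then the middle vertices of all such paths are twins. By~\eqref{eq:twins}, they lie in $\lesssim1$ classes. So only $\lesssim d^4$ triples of classes carry paths. A triple whose first pair is not a link carries at most $m/\Delta^{c_1}$ paths. For large $c_1$ this gives at most $nd^2/\Delta$ paths in all. Every edge starts $\Omega(d)$ paths, and the claim follows.
\end{proof}

\begin{lem}\label{link}
For each link $\Phi\Psi$ there is a bijection $\gamma=\gamma_{\Phi\Psi}:E_\Phi\to E_\Psi$ which extends the matching and is a field isomorphism followed by an affine map. For every $e\in E_\Phi$ it is forced that $\xi(\gamma e)=\phi_{\pi\Phi,\pi\Psi}(\xi e)$.
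\end{lem}

\begin{proof}
The set $\Phi'$ of matched vertices of $\Phi$ has more than $|E_\Phi|^{1/2}$ elements. So for each $e\in E_\Phi$ the map $(x,x')\mapsto x+ex'$ is not injective on $\Phi'\times\Phi'$. Hence $e$ is a quotient of two differences of elements of $\Phi'$. Let $\sigma e\in E_\Psi$ be the same quotient formed from their partners.

Affine maps preserve such quotients, so $\hat e=\widehat{\sigma e}$ is forced. It follows that $\sigma$ is well defined and injective, and that it preserves sums and products. By symmetry it is onto. For two matching edges $xy$ and $x'y'$, put
\[\gamma e=y+(y'-y)\,\sigma\Big(\frac{e-x}{x'-x}\Big).\]
This satisfies the identity for labels, which in turn shows that $\gamma$ extends the matching.
\end{proof}

The same identity gives $\gamma_{\Psi\Phi}=\gamma_{\Phi\Psi}^{-1}$. Linked classes have fields of the same order, and this order is one of $O(\log n)$ powers of $p$. We keep only the links of one order $M$, chosen so that their edges form a graph $G'$ with $\Omega(nd/\log n)$ edges.

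Call a walk $\Phi,\Psi,\Phi'$ along two links \emph{proper} if $\Phi\ne\Phi'$ and the sets $\gamma_{\Phi\Psi}\Phi$ and $\gamma_{\Phi'\Psi}\Phi'$ meet. In that case $\pi\Phi\ne\pi\Phi'$ is forced, since otherwise two distinct vertices would have the same projection and the same label.

\begin{lem}\label{mix}
The links with more than $2s^2/M$ edges contain $\lesssim ndm^{-1/4}$ edges in total. The number of improper walks is $\lesssim d^4m^{-1/2}$.
\end{lem}

\begin{proof}
Let $f_\Phi=1_\Phi-s/M$, a function on $E_\Phi$ with mean zero and $\|f_\Phi\|^2\le s$. Attach to each vertex $x\in\Phi$ the space $\mathbb R^{E_\Phi\times E_\Phi}$ and the vector $U_x=f_\Phi\otimes f_\Phi$. Let $\mathcal A$ be the adjacency operator of $G'$ on the direct sum of these spaces, in which vectors are carried along edges by the maps $\gamma$. It is symmetric, and
\[\langle U,\mathcal A^kU\rangle=\sum_W\langle\gamma_Wf_\Phi,f_{\Phi'}\rangle^2.\]
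Here $W$ runs over the walks of length $k$ in $G'$, the classes $\Phi,\Phi'$ contain the ends of $W$, and $\gamma_W$ is the composite map.

Take $k=4$. Walks that are not paths contribute $O(nd^3s^2)$. For a given first vertex $x$, last class $\Phi'$ and map $\gamma_W$, the last vertex $\gamma_Wx$ is determined, and all the paths are forced to have the same holonomy. As in Step 1, Lemma~\ref{hash} shows that there are $\lesssim d^2/m^2$ of these paths.

The affine group of a field of order $M$ is sharply $2$-transitive. Expanding the square therefore gives
\[\sum_{g\text{ affine}}\langle gf,f'\rangle^2=M\|f\|^2\|f'\|^2\]
for functions $f,f'$ of mean zero. There are $\log_pM$ field isomorphisms. Consequently
\[\|\mathcal A^2U\|^2=\langle U,\mathcal A^4U\rangle\lesssim n\cdot d^2\cdot (d^2/m^2)\cdot m^3=nd^4m.\]
Since $\|U\|^2\lesssim nm^2$, two applications of Cauchy--Schwarz give
\[\|\mathcal AU\|^2\lesssim nd^2m^{3/2},\qquad \langle U,\mathcal AU\rangle\lesssim ndm^{7/4}.\]

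An edge in the link $\Phi\Psi$ contributes $(|\gamma\Phi\cap\Psi|-s^2/M)^2$ to $\langle U,\mathcal AU\rangle$. This is $\gtrsim m^2$ if the link has more than $2s^2/M$ edges, which proves the first statement.

For the second, let $e(\Phi,\Psi)\gtrsim m$ be the number of edges in a link. Then
\[\sum_{\Phi,\Psi,\Phi'}e(\Phi,\Psi)\,e(\Phi',\Psi)\,\langle\gamma_{\Phi\Psi}f_\Phi,\gamma_{\Phi'\Psi}f_{\Phi'}\rangle^2=\sum_\Psi\Big\|\sum_{y\in\Psi}(\mathcal AU)_y\Big\|^2\le s\|\mathcal AU\|^2\lesssim d^4m^{7/2}.\]
For an improper walk with $\Phi\ne\Phi'$ the inner product is $-s^2/M$, so the walk contributes $\gtrsim m^4$. There are $\lesssim d^3$ walks with $\Phi=\Phi'$.
\end{proof}

It follows that there are at least $ND$ links, where
\begin{equation}\label{eq:D}
D=\Theta\Big(\frac{dM}{s\log n}\Big)\gtrsim d.
\end{equation}

The number $\theta$ enters the upper bound only through the next lemma. Put $\nu=M^{1-\theta}/s$.

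\begin{lem}\label{dup}
Suppose that $\Phi_1,\dots,\Phi_k$ are distinct classes linked to $\Psi$, and that all their vertices are twins. Then $k\le\nu$. In particular, if $\Phi,\Psi,\Phi'$ is proper, then at most $\nu$ classes are linked to both $\Phi$ and $\Phi'$.
\end{lem}

\begin{proof}
In a chart, the vertices in question lie in one fiber of the host, and all the links to $\Psi$ give the same affine map on labels. So the sets $\gamma_{\Phi_i\Psi}\Phi_i$ are disjoint, and their union contains no $\ell$-term progression. By~\eqref{eq:cap}, $ks\le M^{1-\theta}$.

For the last statement, $\pi\Phi$ and $\pi\Phi'$ are distinct and so have at most one common neighbor. Thus the classes linked to both consist of twins.
\end{proof}

\begin{lem}\label{two}
We have $\ \nu N/D^2=\Omega(1)\ $ and $\ D=O\big(\nu\,(\nu NM^2/D^2)^5\big)$.
\end{lem}

\begin{proof}
The graph of links has a subgraph with at least $ND/2$ links and minimum degree at least $D/2$. By Lemma~\ref{mix}, there are therefore $\Omega(ND^2)$ proper walks. By Lemma~\ref{dup} there are at most $\nu N^2$. This is the first bound.

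A \emph{fan} consists of classes $C,Z,L_1,H_1,\dots,L_5,H_5$, with links $CZ$, $ZL_i$ and $L_iH_i$, such that the walks
\[C,Z,L_i,\qquad Z,L_i,H_i,\qquad L_i,Z,L_{i'}\quad(i\ne i')\]
are all proper. Without the last condition there are $\Omega(ND^{11})\gtrsim d^{13}$ choices. Only $\lesssim d^{13}m^{-1/2}$ choices violate it. So there are $\Omega(ND^{11})$ fans.

The \emph{outcome} of the walk $C,Z,L_i,H_i$ consists of $H_i$ and the images in $E_{H_i}$ of $0,1\in E_C$ under the composite map. The \emph{signature} of a fan consists of $C$ and its five outcomes. There are at most $N(NM^2)^5$ signatures.

Let $S_\sigma$ be the set of classes $Z$ that occur in a fan with signature $\sigma$. By Lemma~\ref{dup}, $Z$ and $\sigma$ determine the fan up to $\nu^5$ choices. Hence
\[\sum_\sigma|S_\sigma|=\Omega(ND^{11}/\nu^5)\gtrsim d^{13}.\]
It suffices to show that $\sum_\sigma|S_\sigma|\le2t\nu\cdot N(NM^2)^5$. Suppose not. Then Cauchy--Schwarz gives
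\begin{equation}\label{eq:big}
\sum_\sigma|S_\sigma|^2\ge2t\nu\sum_\sigma|S_\sigma|.
\end{equation}

No $S_\sigma$ contains $t+1$ classes such that $Z,C,Z'$ is proper for every two of them. Indeed, in a chart they would have distinct projections. Properness within one fan shows that the $\pi H_i$ are distinct and not incident with $\pi C$. The signature prescribes two values of each of five holonomies, and this contradicts (A). By Tur\'an's theorem, at least $|S_\sigma|^2/t$ ordered pairs $(Z,Z')$ in $S_\sigma$ therefore give improper walks $Z,C,Z'$.

Call a walk $Z,C,Z'$ \emph{heavy} if more than $\Delta^{c_2}d^2/m^2$ outcomes are obtained both from a walk $C,Z,L,H$ with $C,Z,L$ proper and from a walk $C,Z',L',H$. Here $c_2$ is a large absolute constant. We claim that in a heavy walk the vertices of $Z$ and $Z'$ are twins.

There are $\lesssim d$ choices for $L$, and $L$ and $H$ determine the outcome. Each link $LH$ has $\gtrsim m$ edges, and $m^8\lesssim d/m^2$. So for large $c_2$ there are a class $L$ and a vertex $y\in L$ with neighbors in $c_0m^8$ of the corresponding classes $H$. For each of these $H$, the projections of $C,Z,L,H$ and $C,Z',L',H$ are forced to have the same holonomy. Hence the holonomy of the projection of $L,H,L',Z'$ does not depend on $H$. By Lemma~\ref{hash}, $\pi Z'$ is forced to be incident with $\pi L$. Now $\pi Z$ and $\pi Z'$ are both incident with the distinct vertices $\pi C$ and $\pi L$. This proves the claim.

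By Lemma~\ref{dup}, at most $\nu|S_\sigma|$ ordered pairs in $S_\sigma$ are heavy. So by~\eqref{eq:big}, the number of triples $(\sigma,Z,Z')$ with $Z,Z'\in S_\sigma$ and $Z,C,Z'$ improper and not heavy is at least
\[\frac1t\sum_\sigma|S_\sigma|^2-\nu\sum_\sigma|S_\sigma|\ge\nu\sum_\sigma|S_\sigma|\gtrsim d^{13}.\]
On the other hand, there are $\lesssim d^4m^{-1/2}$ improper walks. One that is not heavy occurs with $\lesssim(d^2/m^2)^5\lesssim d^9$ signatures. So there are $\lesssim d^{13}m^{-1/2}$ such triples, a contradiction.
\end{proof}

\subsection{Proofs of the upper bounds}

Note that $m^{10}/d=O(n^{31-21\alpha'})$, and that $m=\Omega(n^{1/21})$ by Lemma~\ref{count}.

\begin{proof}[Proof of Theorem~\ref{main}]
Choose $p_0$ so that $22\theta\le\varepsilon$ and $\alpha\ge1.475$ for all $p\ge p_0$. Suppose that for some fixed $\alpha'>\alpha$ there are arbitrarily large $\cF$-free graphs with $n_0$ vertices and at least $n_0^{\alpha'}$ edges. Since $31-21\alpha\le\theta$, the number $\Delta=m^\varepsilon$ satisfies~\eqref{eq:Delta}.

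By~\eqref{eq:D} and the definitions of $N$ and $\nu$,
\[\frac{\nu N}{D^2}=n^{o(1)}\,mM^{-1-\theta},\qquad \frac D\nu=n^{o(1)}\,dM^{\theta}.\]
So Lemma~\ref{two} gives $M\le m^{1/(1+\theta)+o(1)}$ and
\[d\le n^{o(1)}m^5M^{5-6\theta}\le m^{(10-\theta)/(1+\theta)+o(1)}.\]
Substituting $m=n/d^2$ yields
\[d\le n^{(10-\theta)/(21-\theta)+o(1)}=n^{\alpha-1+o(1)}.\]
This contradicts $d=\Omega(n^{\alpha'-1})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{behrend}]
We use the theorem of Kelley and Meka~\cite{KM}, in the form for general groups~\cite{BS}. It gives absolute constants $c',\beta>0$ such that, in a large abelian group $E$ of odd order, every set with no three-term progression has density at most $\exp(-c'(\log|E|)^\beta)$. We may assume that $\beta\le1/2$.

Suppose that an $\cF$-free graph on $n_0$ vertices has at least $n_0^{\alpha'}:=n_0^{31/21}\exp(-c(\log n_0)^\beta)$ edges, with $n_0$ large. Then $\Delta=\exp(200c(\log n)^\beta)$ satisfies~\eqref{eq:Delta}. Lemma~\ref{field} gives a field $E$ of odd order with $\log|E|=\Theta(\log n)$, and a subset of density $\Delta^{-O(1)}$ with no three-term progression. This is impossible if $c$ is small enough.
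\end{proof}

\begin{proof}[Proof of Corollary~\ref{trace}]
For the lower bound, add the same $r-2$ new vertices to every edge of an $\cF$-free graph, as in~\cite[Lemma 3.1]{FL}. If a copy of $F$ as a trace uses a new vertex, then that vertex lies in every edge of $F$. This is impossible, because $\cF$ contains no forest.

For the upper bound, pass to an $r$-partite subhypergraph $\cH$ with a constant fraction of the edges. It has no induced Berge $C_4$. F\"uredi and Luo show in the proof of~\cite[Theorem 2.2]{FL} that, for $r\ge3$, deleting a suitable part from such a hypergraph leaves $\Omega(|\cH|)$ distinct $(r-1)$-sets. An induced Berge $F$ in this $(r-1)$-uniform hypergraph gives one in $\cH$. Repeating the step, we reach an $\cF$-free graph with $\Omega(|\cH|)$ edges.
\end{proof}

\end{document}
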